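\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\En}{\mathcal E}
\newcommand{\dimF}{\dim_{\mathrm F}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\newcommand{\boldparagraph}[1]{\par\smallskip\noindent\textbf{#1}\ }

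\title[Fourier dimension of harmonic measure]
{The Fourier Dimension of Harmonic Measure for Planar Brownian Motion and SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Mandelbrot--Kahane problem for the harmonic measure of planar Brownian motion and of Schramm--Loewner evolution. The harmonic measure of a planar Brownian path, seen from infinity, almost surely has Fourier dimension $11/12$. For every $\kappa>0$, the harmonic measure of a whole-plane $\SLE_\kappa$ hull almost surely has Fourier dimension $\frac12(1-b+\sqrt{b^2+2b})$, where $b=(4+\kappa)^2/(8\kappa)$. The exponent is optimal along every line of frequencies, and none of these measures is Salem.

Both results follow from a square-root cancellation theorem for random continua whose law varies smoothly under Schiffer variations. That theorem assumes no independence and no moment bound on local masses. Its proof caps the local energy, discards the cells that have no hole nearby, and obtains concentration over frequency annuli by integrating by parts along a variation supported in a hole.
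\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The historical problem and harmonic measure}

For a nonzero finite Borel measure $\nu$ on $\R^d$, write
$\widehat\nu(\xi)=\int e^{-2\pi i\xi\cdot x}\,d\nu(x)$ and
$\En_\rho(\nu)=(\nu\otimes\nu)\{|x-y|\le\rho\}$. The Fourier and correlation dimensions of $\nu$ are
\[
\dimF\nu=\sup\{0\le s\le d:\widehat\nu(\xi)=O(|\xi|^{-s/2})\},
\qquad
\dim_2\nu=\liminf_{\rho\downarrow0}\frac{\log\En_\rho(\nu)}{\log\rho}.
\]
The Fourier formula for Riesz energies \cite{Mattila} gives
\begin{equation}\label{E:trivial}
\dimF\nu\le\dim_2\nu .
\end{equation}
There is no converse: length on a planar segment has correlation dimension one, and its transform does not tend to zero.

Mandelbrot \cite{Mandelbrot} asked for the spectral exponent of his cascades, and Kahane \cite{Kahane93} extended the question to naturally occurring random measures. As in \cite{Source}, we understand the resulting problem to have four parts for each model: the Rajchman property $\widehat\nu(\xi)\to0$, polynomial decay, the value of $\dimF\nu$, and the Salem property $\dimF\nu=\dimH\nu$.

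\boldparagraph{Multiplicative models.}
Equality in \eqref{E:trivial} was proved for interval cascades in \cite{CHQW,CLS}. For subcritical Gaussian multiplicative chaos it was asked by Garban and Vargas \cite{GV} and proved in \cite{LQT}; see \cite{OV} for higher dimensions. Cai, Cheng, Fang, Li, Qu and Xiao \cite{Source} reached the minimal integrability threshold for cascades by a capping argument, which is the starting point of this paper. Critical chaos has since been treated in \cite{CCFG1,CCFG2}. In all these models the measure is built from independent layers of randomness.

\boldparagraph{Harmonic measure and the remaining problem.}
Harmonic measure on conformally invariant random sets is another classical source of multifractality. Its Hausdorff dimension is one, by Makarov's theorem \cite{Makarov}. For Brownian paths, Lawler \cite{Lawler99} expressed its multifractal spectrum through intersection exponents, which were computed by Lawler, Schramm and Werner \cite{LSW2}. Duplantier \cite{Duplantier} predicted the spectrum for general conformally invariant curves. For SLE, the prediction was proved in mean by Beliaev and Smirnov \cite{BS} (see also \cite{BDZ}), and almost surely by Gwynne, Miller and Sun \cite{GMS}.

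These results describe the masses of small discs, so they bound the Fourier dimension only from above. Polynomial decay is known for equilibrium measures on hyperbolic Julia sets not contained in a circle, by the transfer-operator argument of Leclerc \cite{Leclerc}. For Brownian motion and SLE, we know of no earlier proof that harmonic measure is even Rajchman. We answer all four parts of the problem for both models.

\subsection{Nonlocality, uniformity, and missing moments}

Three features separate this problem from its multiplicative counterparts.

\boldparagraph{The nonlocal obstruction.}
The harmonic measure of a disc depends on the whole set, since distant parts screen it. There is no evident conditioning that makes the masses of different discs independent, and no tree along which to expand the transform.

\boldparagraph{The size of an annulus.}
A bound on $|\xi|\asymp N$ involves polynomially many essentially different frequencies. Thus a second-moment estimate at each frequency cannot give the sharp exponent. One needs failure probabilities smaller than a large power of $1/N$.

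\boldparagraph{The moment obstruction.}
High moments of $\widehat\nu(\xi)$ involve high moments of $\En_{1/N}(\nu)$, and hence the joint behavior of harmonic measure at arbitrarily many places. The upper bounds quoted above concern only its first moment.

\subsection{Standing conventions and main theorems}

We identify $\R^2$ with $\CC$. A \emph{continuum} is a compact connected set $K\subset\CC$ with more than one point. Let $\Omega_K$ be the unbounded component of $\CC\setminus K$, and let $\omega_K$ be its harmonic measure with pole at infinity.

\begin{theorem}[Brownian Fourier-dimension theorem]\label{T:BM}
Let $W$ be a planar Brownian motion. Then, almost surely,
\[
\dimF\omega_{W[0,1]}=\frac{11}{12}.
\]
\end{theorem}

For $\kappa>0$, put
\begin{equation}\label{E:D}
b=\frac{(4+\kappa)^2}{8\kappa},
\qquad
D_\kappa=\frac{1-b+\sqrt{b^2+2b}}2 .
\end{equation}
Then $\sqrt2-\frac12=D_4\le D_\kappa<1$ and $D_{8/3}=D_6=11/12$.

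\begin{theorem}[SLE Fourier-dimension theorem]\label{T:SLE}
Let $\kappa>0$, and let $K_0$ be the hull of whole-plane $\SLE_\kappa$ at the time when its logarithmic capacity is one. Then, almost surely,
\[
\dimF\omega_{K_0}=D_\kappa .
\]
\end{theorem}

Both theorems come from a general criterion. Given $w\in\CC$, $0<r\le1$ and a unit complex number $\mathbf e$, define
\begin{equation}\label{E:Schiffer}
p(z)=
\begin{cases}
\mathbf e\,r^2/(z-w),&|z-w|\ge r,\\
\mathbf e\,\overline{(z-w)},&|z-w|<r,
\end{cases}
\qquad
\Phi_v(z)=z+vp(z),\quad -\tfrac12\le v\le\tfrac12 .
\end{equation}
This is Schiffer's interior variation \cite{Schiffer}. We call $H=\overline B(w,10r)$ its \emph{hole}.

\begin{definition}[Schiffer regularity]\label{D:regular}
A random continuum $K$ is \emph{Schiffer regular} if there are constants $v_1\in(0,\frac12]$ and $(C_k)_{k\ge0}$ with the following property. For every $(w,r,\mathbf e)$ there is a random smooth function $v\mapsto R_v$ on $[-v_1,v_1]$, defined on $\{H\subset\Omega_K\}$, such that $|\partial_v^kR_v|\le C_k$ for all $k$, and
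\begin{equation}\label{E:regular}
\E\bigl[F(K);\,\Phi_v(H)\subset\Omega_K\bigr]
=
\E\bigl[F(\Phi_vK)R_v;\,H\subset\Omega_K\bigr]
\end{equation}
for every $|v|\le v_1$ and every bounded Borel function $F$ on the space of continua.
\end{definition}

\begin{theorem}[Square-root cancellation]\label{T:main}
Let $K$ be Schiffer regular. Almost surely, for every $\eps>0$ and all sufficiently large $|\xi|$,
\[
|\widehat{\omega_K}(\xi)|^2\le|\xi|^{\eps}\,\En_{1/|\xi|}(\omega_K).
\]
In particular, $\dimF\omega_K=\dim_2\omega_K$ almost surely.
\end{theorem}

\begin{corollary}[No exceptional directions]\label{C:main}
Let $\omega$ be either of the measures in Theorems~\ref{T:BM} and~\ref{T:SLE}, and let $D$ be the corresponding exponent. Almost surely, $\omega$ is Rajchman and is not Salem, and every orthogonal projection of $\omega$ to a line has Fourier dimension and correlation dimension $D$.
\end{corollary}

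\subsection{Ideas of the proof}

We take the order of the argument from \cite{Source}. There, the random contributions are capped first, so that concentration needs no higher moment and pays for a planar frequency grid. Whatever is excluded from the capped skeleton is bounded by positive mass. We implement this scheme without a martingale: a cap is admissible here when it is smooth along Schiffer variations, and this takes the place of predictability.

\boldparagraph{A capped skeleton.}
For $|\xi|\asymp N$, split $\widehat{\omega_K}(\xi)$ over cells of size $\delta$ slightly larger than $1/N$. We multiply by a smooth cap that forces the sum of the squared cell masses to be $O(V)$. Only $O(\log N)$ values of $V$ are relevant, so the right one can be selected after $K$ has been sampled.

\boldparagraph{Safe cells.}
Suppose that $\Omega_K$ contains no disc of a suitable radius $r\ll\delta$ in an annulus around a cell. Brownian motion can then hardly reach the cell, and its mass is $O(e^{-c\delta/r})$. Such cells are discarded for all frequencies at once.

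\boldparagraph{Isolated cells.}
Every other cell has a hole nearby. A variation in that hole moves the cell by about $vr^2/\delta$, and it moves distant cells much less. Expand an even moment of the skeleton, as in Kahane's treatment of random images \cite{Kahane85}. A term with an isolated cell has a phase that is linear in $v$, with slope of order $Nr^2/\delta$. Its amplitude varies more slowly, so averaging \eqref{E:regular} over $v$ makes it negligible. The cap controls all remaining terms.

\boldparagraph{The two models.}
For Brownian motion, \eqref{E:regular} follows from conformal invariance. For SLE we use the radial form of the restriction martingale of Lawler, Schramm and Werner \cite{LSW03}. Deformations that are conformal near the curve also appear in work on SLE loop measures by Gordina, Qian and Wang \cite{GQW} and by Baverez and Jego \cite{BJ}. Here we need bounds on every derivative of the density, uniform in the size and position of the hole.

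\subsection{Scope and organization}

The number $D_\kappa$ is the value at $2$ of Duplantier's spectrum, and its identification with the correlation dimension is a consequence of the cited literature. We include that deduction because the published statements have a different form. The new part is the cancellation. We do not determine subpolynomial corrections to the decay.

Section~\ref{S:prelim} fixes notation and states the quoted results. Section~\ref{S:geometry} contains the deterministic estimates, and Section~\ref{S:assembly} proves Theorem~\ref{T:main}. Section~\ref{S:models} verifies Schiffer regularity. Section~\ref{S:dimension} computes the correlation dimensions and completes the proofs.

\section{Conformal preliminaries and notation}\label{S:prelim}

\subsection{Uniformization and cutoffs}

For a continuum $K$, put $\widehat\Omega_K=\Omega_K\cup\{\infty\}$ and $d_K(z)=\dist(z,\CC\setminus\Omega_K)$. Let $g=g_K$ be the conformal map of $\widehat\Omega_K$ onto the unit disc $\DD$ with $g(z)\sim\capa(K)/z$ at infinity, and let $f=g^{-1}$. Then $\omega_K$ is the image of $dx/2\pi$ under the nontangential limit $x\mapsto f(e^{ix})$. Write $G=-\log|g|$ for the Green function with pole at infinity, and
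\[
P(\zeta,x)=\operatorname{Re}\frac{e^{ix}+\zeta}{e^{ix}-\zeta}
=\frac{1-|\zeta|^2}{|e^{ix}-\zeta|^2}.
\]

We use the Koebe theorems and the Beurling estimate as in \cite[Chapter~3]{Lawler05}. The latter says that if a continuum joins two concentric circles of radii $t<R$, then Brownian motion started on either circle reaches the other before the continuum with probability at most $C(t/R)^{1/2}$.

Fix a smooth $\vartheta:\R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Fix a smooth $\psi\ge0$ supported in $\DD$ whose translates by $\mathbb Z^2$ sum to $1$; thus $\int\psi=1$. Finally, on $\R$ or $\CC$, let
\[
m(z)=\exp\bigl(-\sqrt{1+|z|^2}\bigr).
\]
Every derivative of $m$ is bounded by a constant multiple of $m$, and $m(z+z')\le e^{|z'|}m(z)$.

\subsection{The Dirichlet space under a variation}\label{SS:Dirichlet}

The function $p$ in \eqref{E:Schiffer} is $1$-Lipschitz and $|p|\le r$. Hence $\Phi_v$ is a bi-Lipschitz homeomorphism of $\CC$ that moves points by at most $r/2$. It is conformal off $\overline B(w,r)$ and equals $z+O(1/z)$ at infinity. Also $\Omega_{\Phi_vK}=\Phi_v(\Omega_K)$.

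Let $\mathcal D_K$ be the completion of the real space $C_c^\infty(\widehat\Omega_K)$ in the norm $\|\nabla u\|_2$. Its elements are extended by zero, and $g$ identifies it with $H^1_0(\DD)$. Composition with $\Phi_v$ maps $\mathcal D_{\Phi_vK}$ onto $\mathcal D_K$. It turns the Dirichlet form into
\[
\langle L_vu,u'\rangle=\int A_v\nabla u\cdot\nabla u',
\qquad
A_v=J_v(D\Phi_v)^{-1}(D\Phi_v)^{-\mathsf T},
\quad J_v=\det D\Phi_v .
\]
Off $B(w,r)$ we have $A_v=I$. On $B(w,r)$, the matrix $A_v$ is constant in space, is smooth in $v$, and has eigenvalues in $[\frac13,3]$. Differentiating $L_vL_v^{-1}=I$ therefore gives
\begin{equation}\label{E:resolvent}
\|\partial_v^kL_v^{-1}\|\le C_k,
\end{equation}
with constants independent of $K,w,r,\mathbf e$. We identify bounded functionals on $\mathcal D_K$ with their Riesz representatives.

\subsection{Whole-plane SLE and quoted results}

Whole-plane $\SLE_\kappa$ from $0$ is the increasing family of filled continua $(K_t)_{t\in\R}$, with $\capa K_t=e^t$ and $\bigcap_tK_t=\{0\}$, for which $g_t=g_{K_t}$ solves
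\begin{equation}\label{E:Loewner}
\partial_tg_t=g_t\,\frac{e^{iU_t}+g_t}{e^{iU_t}-g_t}.
\end{equation}
Here $e^{iU_t}$ is stationary Brownian motion on the circle, with $d\langle U\rangle_t=\kappa\,dt$. The hull $K_t$ has the law of $e^tK_0$. Given the past at time $t$, the image of the future under $g_t$ is radial $\SLE_\kappa$; see \cite[Chapters~4 and~6]{Lawler05}.

The next four facts are used only in Section~\ref{S:dimension}.

\begin{fact}[Average integral means \cite{BS,BDZ}]\label{F:BS}
Let $f_0=g_0^{-1}$ and $0\le\alpha\le1$. Then
\[
\limsup_{t\downarrow0}
\frac{\log\int_0^{2\pi}\E|f_0'((1-t)e^{ix})|^{-\alpha}\,dx}{\log(1/t)}
=\alpha+2b\bigl(1-\sqrt{1+\alpha/b}\bigr).
\]
\end{fact}

The references state this for the exterior map $f_0(1/\zeta)$, which has the same exponent. For a conformal map $f$ of $\DD$, let
\[
\Theta_s(f)=\{\zeta\in\partial\DD:|f'((1-t)\zeta)|=t^{-s+o(1)}\text{ as }t\downarrow0\}.
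\]

\begin{fact}[{Almost sure spectrum \cite[Theorem~1.1 and its corollary for $\SLE_\kappa(\underline\rho)$, $\kappa>0$]{GMS}}]\label{F:GMS}
Fix $s\in(-1,0)$ such that $\gamma(s):=1-bs^2/(1+s)>0$. Let $\eta$ be chordal $\SLE_\kappa$ in $\DD$. Almost surely, for every $t>0$, every conformal map $f$ of $\DD$ onto a component of $\DD\setminus\eta[0,t]$ satisfies $\dimH\Theta_s(f)=\gamma(s)$. For $\kappa=8/3$, the same holds for the complementary components of a complete chordal $\SLE_{8/3}(2)$ curve.
\end{fact}

\begin{fact}[Intersection exponent \cite{LSW2,LSWsharp}]\label{F:xi}
Start four independent planar Brownian motions uniformly on the unit circle, and stop them at radius $R$. The union of the first two paths is disjoint from the union of the last two with probability $R^{-35/12+o(1)}$ as $R\to\infty$.
\end{fact}

A \emph{half-plane excursion} is a path from $0$ whose real part is Brownian motion and whose imaginary part is an independent three-dimensional Bessel process.

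\begin{fact}[Excursions]\label{F:exc}
\leavevmode
\begin{enumerate}
\item The right boundary of the union of two independent half-plane excursions is an $\SLE_{8/3}(2)$ curve. It is simple and meets $\R$ only at $0$ \cite[Sections~4 and~8]{LSW03}.
\item Let $\tau$ be the time at which $\operatorname{Im}W$ is minimal on $[0,1]$. Given $\tau$, the joint law of $(W_{\tau-t}-W_\tau)_{t\le\tau}$ and $(W_{\tau+t}-W_\tau)_{t\le1-\tau}$ is absolutely continuous with respect to that of two independent half-plane excursions run for these times.
\end{enumerate}
\end{fact}

Part (2) combines Denisov's decomposition into two meanders \cite{Denisov} with Imhof's relation \cite{Imhof}.

\section{Hole geometry and the variation of harmonic measure}\label{S:geometry}

Everything in this section is deterministic. Constants do not depend on $K$ or on $(w,r,\mathbf e)$.

\subsection{The boundary reparametrization}

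Suppose that $H\subset\Omega_K$. The homeomorphism $h_v=g_{\Phi_vK}\circ\Phi_v\circ f$ of $\DD$ fixes $0$ and is conformal off $g(\overline B(w,r))$. By reflection it extends conformally across $\partial\DD$, and we write $h_v(e^{ix})=e^{i\phi_v(x)}$. A change of variables on the circle gives, for bounded Borel $F$,
\begin{equation}\label{E:pullback}
\int F\,d\omega_{\Phi_vK}
=\frac1{2\pi}\int_0^{2\pi}F\bigl(\Phi_v(f(e^{ix}))\bigr)\,\phi_v'(x)\,dx .
\end{equation}
Set
\[
a=g(w),\qquad \lambda=\frac{r|g'(w)|}{1-|a|^2}.
\]

\begin{lemma}[Variation estimate]\label{L:variation}
We have $\lambda\le1$. For $k\ge0$ and $j\in\{0,1,2\}$,
\begin{equation}\label{E:variation}
\bigl|\partial_v^k\partial_x^j(\phi_v'(x)-1)\bigr|
\le C_k\frac{\lambda(1-|a|)^2}{|e^{ix}-a|^{2+j}},
\qquad
\Bigl|\partial_v^k\log\frac{\capa\Phi_vK}{\capa K}\Bigr|\le C_k .
\end{equation}
In particular, $|\partial_v^k\phi_v'|\le C_k$, and there is an absolute $v_0\in(0,\frac12]$ such that $\frac12\le\phi_v'\le2$ for $|v|\le v_0$.
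\end{lemma}

\begin{proof}
Write $B=B(w,r)$. The map $g$ is univalent on $B(w,10r)$ with values in $\DD\setminus\{0\}$. The one-quarter theorem gives
$r|g'(w)|\le\frac25\min\{|a|,1-|a|\}$, so $\lambda\le1$. The growth and distortion theorems then give, on $B$,
\[
|g'|\le2|g'(w)|,\qquad |g-a|\le\tfrac12\min\{|a|,1-|a|\}.
\]
Since $|\nabla G|=|g'/g|$, it follows that
\begin{equation}\label{E:norms}
\|\nabla G\|_{L^2(B)}\le C(1-|a|),
\qquad
\bigl\|\nabla_y\partial_x^jP(g(y),x)\bigr\|_{L^2(B)}
\le\frac{C\lambda(1-|a|)}{|e^{ix}-a|^{2+j}} .
\end{equation}

Let $u_v=-\log|g_{\Phi_vK}\circ\Phi_v|-G$. In the disc coordinate this is $\log|\zeta/h_v(\zeta)|$, which is Lipschitz and vanishes on $\partial\DD$. Thus $u_v\in\mathcal D_K$. In $\Omega_K$, the function $G$ is harmonic and $\operatorname{div}(A_v\nabla(G+u_v))=0$. Moreover, $u_v$ is harmonic at infinity. Hence
\[
\int A_v\nabla u_v\cdot\nabla u'=\int_B(I-A_v)\nabla G\cdot\nabla u'
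\qquad(u'\in\mathcal D_K).
\]
By \eqref{E:resolvent} and \eqref{E:norms}, $u_v$ is smooth in $v$, and the vector field $Y_v=(I-A_v)\nabla(G+u_v)$ satisfies
\[
\|\partial_v^kY_v\|_2\le C_k(1-|a|).
\]
This field vanishes off $B$, and the equation reads $\int\nabla u_v\cdot\nabla u'=\int Y_v\cdot\nabla u'$. If $G(z,y)$ denotes the Green function of $\widehat\Omega_K$, we obtain
\[
u_v(z)=\frac1{2\pi}\int_BY_v(y)\cdot\nabla_yG(z,y)\,dy
\qquad(z\notin\overline B).
\]
Evaluate this at infinity, and take its inward normal derivative at $e^{ix}$ in the disc coordinate. The results are
\[
\log\frac{\capa K}{\capa\Phi_vK}=\frac1{2\pi}\int_BY_v\cdot\nabla G,
\qquad
\phi_v'(x)-1=\frac1{2\pi}\int_BY_v(y)\cdot\nabla_yP(g(y),x)\,dy .
\]
Cauchy--Schwarz and \eqref{E:norms} prove \eqref{E:variation}. The last assertions follow from $|e^{ix}-a|\ge1-|a|$ and $\phi_0'=1$.
\end{proof}

\subsection{Smooth detection of holes}

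The distance $d_{\Phi_vK}(y)$ need not be smooth in $v$. We replace it by a quantity defined through the Dirichlet space.

\begin{lemma}[Hole cutoffs]\label{L:detector}
There is an absolute constant $M_0$ with the following property. For $0<r\le1$ and $y\in\CC$, there is a Borel function $\eta_y(K)\in[0,1]$ such that:
\begin{enumerate}
\item $\eta_y(K)=1$ if $d_K(y)\ge M_0r$;
\item $\eta_y(K)=0$ if $d_K(y)\le12r$ and $\diam K\ge r$;
\item $|\partial_v^k\eta_y(\Phi_vK)|\le C_k$ if $\diam K\ge r$, for every variation of radius $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first note that if $\diam K\ge r$ and $d_K(y)\le Mr$, then
\begin{equation}\label{E:Poincare}
\int_{B(y,2r)}u^2\le C_Mr^2\|\nabla u\|_2^2\qquad(u\in\mathcal D_K).
\end{equation}
Indeed, choose $z_0\notin\Omega_K$ with $|z_0-y|\le Mr$. The connected set $\CC\setminus\Omega_K$ meets every circle about $z_0$ of radius less than $r/2$. The one-dimensional Poincar\'e inequality on these circles bounds $\int_{B(z_0,r/2)}u^2$ by $Cr^2\|\nabla u\|_2^2$. The usual Poincar\'e inequality on $B(z_0,(M+2)r)$ then gives \eqref{E:Poincare}.

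Let $\Gamma_y(K)$ be the squared norm of the functional
\[
u\mapsto\int r^{-2}\psi\bigl((z-y)/r\bigr)u(z)\,dz
\]
on $\mathcal D_K$. By \eqref{E:Poincare}, there is an absolute $a_0$ such that $\Gamma_y(K)\le a_0$ under the hypotheses of (2). If $d_K(y)\ge Mr$ with $M>1$, the test function $\min\{\log M,\log^+(Mr/|z-y|)\}$ gives $\Gamma_y(K)\ge(2\pi)^{-1}\log M$. Thus (1) and (2) hold for
\[
\eta_y=\vartheta(\Gamma_y/a_0),\qquad M_0=e^{4\pi a_0}.
\]

If $d_K(y)\ge(M_0+1)r$, then $\eta_y(\Phi_vK)=1$ for all $v$. Otherwise, write
\[
\Gamma_y(\Phi_vK)=\langle L_v^{-1}\ell_v,\ell_v\rangle,
\qquad
\ell_v(u)=\int r^{-2}\psi\bigl((\Phi_v(z)-y)/r\bigr)J_v(z)u(z)\,dz .
\]
The density of $\ell_v$ is supported in $B(y,2r)$, and its $v$-derivatives are $O_k(r^{-2})$. By \eqref{E:Poincare}, $\|\partial_v^k\ell_v\|\le C_k$. Together with \eqref{E:resolvent}, this proves (3).
\end{proof}

\subsection{The safe region}

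For $\delta\ge r$ and $z\in\CC$, define
\begin{equation}\label{E:chi}
\mathcal N_z=\{y\in r\mathbb Z^2:19\delta\le|y-z|\le31\delta\},
\qquad
\chi_z=1-\prod_{y\in\mathcal N_z}(1-\eta_y).
\end{equation}

\begin{lemma}[Safe cells]\label{L:safe}
If $\diam K\ge\delta$ and $\chi_z(K)<1$, then $\omega_K(B(z,\delta))\le Ce^{-c\delta/r}$.
\end{lemma}

\begin{proof}
We may assume that $\delta/r$ is large. By Lemma~\ref{L:detector}(1), $d_K<M_0r$ on $\mathcal N_z$. Hence $d_K\le(M_0+1)r$ on the annulus $20\delta\le|x-z|\le30\delta$. By the Beurling estimate there is an absolute $M_1$ such that Brownian motion from any point of this annulus travels distance $M_1r$ within $\Omega_K$ with probability at most $\frac12$. To cross the annulus it must make at least $c\delta/r$ successive such steps. The strong Markov property proves the bound.
\end{proof}

\section{The capped skeleton and annular assembly}\label{S:assembly}

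Let $K$ be Schiffer regular, and decrease $v_0$ so that $v_0\le v_1$. Fix $0<\eps<1/10$. For large $N=2^n$, use the scales
\[
r=N^{-1+4\eps},\qquad\delta=N^{-1+5\eps}.
\]
Then $\#\mathcal N_z\le CN^{2\eps}$ and $Nr^2/\delta=N^{3\eps}$. Constants may depend on $\eps$ and on the constants in Definition~\ref{D:regular}, but not on $N$, $\xi$, or the cap level $V$ below.

\subsection{The energy cap}

Define
\[
\mathcal V(K)=\iint m\bigl((x-y)/\delta\bigr)\,d\omega_K(x)\,d\omega_K(y),
\qquad
\Pi_V(K)=1-\vartheta\bigl(\mathcal V(K)/V\bigr),
\]
where $N^{-2}\le V\le1/16$. Thus $\Pi_V=1$ when $\mathcal V\le V$, and $\Pi_V=0$ when $\mathcal V\ge2V$.

\begin{lemma}\label{L:cap}
If $\diam K\le\delta$, then $\Pi_V(K)=0$. For every variation of radius $r$ with $H\subset\Omega_K$, we have $|\partial_v^k\Pi_V(\Phi_vK)|\le C_k$ on $[-v_0,v_0]$.
\end{lemma}

\begin{proof}
If $\diam K\le\delta$, then $\mathcal V(K)\ge e^{-\sqrt2}>2V$. For the second assertion, express $\mathcal V(\Phi_vK)$ by \eqref{E:pullback} in each variable. We have $|p|\le\delta$, $\phi_v'\ge\frac12$ and $|\partial_v^k\phi_v'|\le C_k$, and the derivatives of $m$ are dominated by $m$. Therefore
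\[
|\partial_v^k\mathcal V(\Phi_vK)|\le C_k\mathcal V(\Phi_vK).
\]
The derivatives of $\vartheta$ vanish outside $[1,2]$, so the chain rule gives a bound independent of $V$.
\end{proof}

Let $\mathcal Z=\delta\mathbb Z^2\cap B(0,N)$, so that $\#\mathcal Z\le CN^4$. Put $\psi_z(x)=\psi((x-z)/\delta)$, and define the capped skeleton by
\[
X_z(\xi)=\Pi_V(K)\chi_z(K)\int\psi_z(x)e^{-2\pi i\xi\cdot x}\,d\omega_K(x),
\qquad
S_V(\xi)=\sum_{z\in\mathcal Z}X_z(\xi).
\]
Since $\sum_z\psi_z(x)\psi_z(y)\le Cm((x-y)/\delta)$, the cap gives the deterministic bound
\begin{equation}\label{E:QV}
\sum_{z\in\mathcal Z}|X_z(\xi)|^2\le CV .
\end{equation}

\subsection{Cancellation at an isolated cell}

Write $X^{+}=X$ and $X^{-}=\overline X$.

\begin{proposition}[Isolation estimate]\label{P:isolation}
Let $q\ge1$ and $N\le|\xi|<2N$. Suppose that $z_1,\dots,z_{2q}\in\mathcal Z$ satisfy $|z_j-z_1|\ge200q\delta$ for $j\ge2$. Then, for all signs $\sigma_j$ and every $A>0$,
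\[
\Bigl|\E\prod_{j=1}^{2q}X_{z_j}^{\sigma_j}(\xi)\Bigr|\le C_{q,A}N^{-A}.
\]
\end{proposition}

\begin{proof}
We choose a hole, vary it, and integrate by parts.

\boldparagraph{Choice of the hole.}
Order $\mathcal N_{z_1}$ arbitrarily and write
\[
\chi_{z_1}=\sum_{w\in\mathcal N_{z_1}}\eta_w\prod_{y\prec w}(1-\eta_y).
\]
Fix $w$, and let $F(K)$ be the product in the statement with $\chi_{z_1}$ replaced by the corresponding summand. There are $O(N^{2\eps})$ summands, so it suffices to bound $\E F(K)$. Use the variation with center $w$, radius $r$, and the direction $\mathbf e$ for which $\bar\xi\mathbf e/(z_1-w)>0$.

By Lemmas~\ref{L:cap} and~\ref{L:detector}(2), $F(K)\ne0$ implies $d_K(w)>12r$, and hence $\Phi_v(H)\subset\Omega_K$. Fix a smooth probability density $\varrho$ compactly supported in $(-v_0,v_0)$. Averaging \eqref{E:regular} gives
\begin{equation}\label{E:average}
\E F(K)=\E\Bigl[\int\varrho(v)R_vF(\Phi_vK)\,dv;\ H\subset\Omega_K\Bigr].
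\end{equation}
We bound the inner integral for each realization. We may assume $\diam K\ge\delta/2\ge r$, since otherwise $\Pi_V(\Phi_vK)=0$ for all $v$.

\boldparagraph{The amplitude.}
Apply \eqref{E:pullback} to each of the $2q$ integrals, and put $y_j=f(e^{ix_j})$. The inner integral in \eqref{E:average} becomes an average over $(x_1,\dots,x_{2q})$ of a unimodular factor times
\begin{equation}\label{E:osc}
\int\mathcal A(v)e^{-2\pi iv\Lambda}\,dv,
\qquad
\Lambda=\sum_{j=1}^{2q}\sigma_j\,\xi\cdot p(y_j).
\end{equation}
The amplitude $\mathcal A(v)$ is the product of
\[
\varrho(v)\,R_v\,\Pi_V(\Phi_vK)^{2q}\prod_{j=1}^{2q}\psi_{z_j}(\Phi_v(y_j))\,\phi_v'(x_j)
\]
and the $2q$ hole factors evaluated at $\Phi_vK$. The displayed expression has bounded derivatives of every order, by Definition~\ref{D:regular} and Lemmas~\ref{L:variation} and~\ref{L:cap}. Each hole factor is a product of $O(N^{2\eps})$ functions with values in $[0,1]$, or one minus such a product. Lemma~\ref{L:detector}(3) and the Leibniz rule give
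\begin{equation}\label{E:amplitude}
|\mathcal A^{(k)}(v)|\le C_{q,k}N^{2\eps k}.
\end{equation}

\boldparagraph{The phase.}
The amplitude vanishes identically unless $|y_j-z_j|\le2\delta$ for every $j$. In that case $(z_1-w)/(y_1-w)$ is within $2/17$ of $1$. By the choice of $\mathbf e$,
\[
\xi\cdot p(y_1)=\operatorname{Re}\frac{\bar\xi\mathbf e\,r^2}{y_1-w}
\ge\frac{15}{17}\cdot\frac{|\xi|r^2}{31\delta}
\ge\frac{|\xi|r^2}{40\delta}.
\]
For $j\ge2$ we have $|y_j-w|\ge(200q-33)\delta\ge160q\delta$, so
\[
\sum_{j\ge2}|\xi\cdot p(y_j)|\le\frac{|\xi|r^2}{80\delta}.
\]
Thus $|\Lambda|\ge N^{3\eps}/80$. Integrating by parts $k$ times and using \eqref{E:amplitude}, we bound \eqref{E:osc} by $C_{q,k}N^{-\eps k}$. Since $k$ is arbitrary, the proposition follows.
\end{proof}

\begin{proposition}[Capped concentration]\label{P:moments}
For every integer $q\ge1$ and $N\le|\xi|<2N$, one has $\E|S_V(\xi)|^{2q}\le C_qV^q$.
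\end{proposition}

\begin{proof}
Expand the power as a sum over $\mathcal Z^{2q}$. For each tuple, join distinct indices $i,j$ when $|z_i-z_j|<200q\delta$.

There are at most $C_qN^{8q}$ tuples. By Proposition~\ref{P:isolation} with $A=10q$, those whose graph has an isolated vertex contribute at most $C_qN^{-2q}\le C_qV^q$.

Group the other tuples according to the partition of the indices into connected components. In a component with $k\ge2$ indices, each position determines the others up to $C_q$ choices. By the arithmetic--geometric mean inequality and \eqref{E:QV}, the sum of the absolute products over its possible positions is at most
\[
C_q\sum_z|X_z|^k\le C_q\Bigl(\sum_z|X_z|^2\Bigr)^{k/2}\le C_qV^{k/2}.
\]
Multiply over components and sum over the finitely many partitions.
\end{proof}

\subsection{Conclusion of the annular argument}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Write $\omega=\omega_K$.

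\boldparagraph{Gridding.}
Choose a deterministic $N^{-3}$-net of $\{N\le|\xi|<2N\}$ with $O(N^8)$ points, and take $q$ with $2q\eps\ge10$. Proposition~\ref{P:moments} gives
\[
\PP\bigl(|S_V(\xi)|>N^\eps V^{1/2}\bigr)\le CN^{-10}.
\]
Sum over the net and over the $O(\log N)$ powers of two $V\in[N^{-2},1/16]$. By Borel--Cantelli, almost surely for all large $N=2^n$,
\begin{equation}\label{E:grid}
|S_V(\xi)|\le N^\eps V^{1/2}
\quad\text{for all these $\xi$ and $V$.}
\end{equation}

\boldparagraph{Removal of the cutoffs.}
Fix such a realization. For large $N$, we have $K\subset B(0,N-1)$ and $\diam K\ge\delta$. Since $\omega$ has no atoms, $\mathcal V(K)\to0$. Covering $K$ by $O(\delta^{-2})$ squares and applying Cauchy--Schwarz gives $\mathcal V(K)\ge c_K\delta^2\ge N^{-2}$. Thus one of the levels satisfies $\mathcal V(K)\le V\le2\mathcal V(K)$.

For this level $\Pi_V(K)=1$. By Lemma~\ref{L:safe}, uniformly in $\xi$,
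\[
|\widehat\omega(\xi)-S_V(\xi)|
\le\sum_{z\in\mathcal Z}(1-\chi_z)\int\psi_z\,d\omega
\le CN^4e^{-cN^\eps}.
\]
The function $\widehat\omega$ is $2\pi N$-Lipschitz. Hence \eqref{E:grid} yields
\[
\sup_{N\le|\xi|<2N}|\widehat\omega(\xi)|^2\le CN^{2\eps}\mathcal V(K).
\]

\boldparagraph{Return to the frequency scale.}
Partition the plane into squares $Q$ of side $1/(4N)$, with centers $z_Q$. Using $2\omega(Q)\omega(Q')\le\omega(Q)^2+\omega(Q')^2$, we get
\[
\mathcal V(K)
\le C\sum_{Q,Q'}m\Bigl(\frac{z_Q-z_{Q'}}\delta\Bigr)\omega(Q)\omega(Q')
\le C(N\delta)^2\sum_Q\omega(Q)^2
\le CN^{10\eps}\En_{1/(2N)}(\omega).
\]
Therefore $|\widehat\omega(\xi)|^2\le C|\xi|^{12\eps}\En_{1/|\xi|}(\omega)$ for all large $|\xi|$. Letting $\eps$ run through a sequence tending to zero proves the inequality. It gives $\dimF\omega\ge\dim_2\omega$, and \eqref{E:trivial} gives equality.
\end{proof}

\section{Schiffer regularity of Brownian motion and SLE}\label{S:models}

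A variation changes the starting point and the size of the set, so we randomize both. Let $X\in\CC$ and $T\in\R$ have densities proportional to $m$, independently of each other and of the model.

\subsection{Brownian paths}

\begin{proposition}\label{P:BM-regular}
The continuum $K=X+W[0,e^T]$ is Schiffer regular.
\end{proposition}

\begin{proof}
Let $\mathbf W$ be the $\sigma$-finite measure on Brownian paths $\beta:[0,t]\to\CC$ under which the starting point and the duration have Lebesgue distribution. Our random path has density proportional to $m(\beta_0)m(\log t)/t$ with respect to $\mathbf W$.

For a path avoiding $H$, let $\beta^v$ be the usual time change of $\Phi_v\circ\beta$. Its duration is $t_v=\int_0^t|\Phi_v'(\beta_u)|^2\,du$. Conformal invariance, followed by substitution in the starting point and in the duration, gives for $F\ge0$
\[
\mathbf W\bigl[F(\beta);\beta\cap\Phi_v(H)=\emptyset\bigr]
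=\mathbf W\bigl[F(\beta^v)|\Phi_v'(\beta_0)|^2|\Phi_v'(\beta_t)|^2;\beta\cap H=\emptyset\bigr].
\]
Also, $\Phi_v(H)\subset\Omega_{\Phi_vK}$ if and only if $H\subset\Omega_K$. Thus \eqref{E:regular} holds with
\[
R_v=\frac{m(\Phi_v(\beta_0))}{m(\beta_0)}\cdot
\frac{m(\log t_v)}{m(\log t)}\cdot\frac t{t_v}\cdot
|\Phi_v'(\beta_0)|^2|\Phi_v'(\beta_t)|^2 .
\]
The quantities $|\Phi_v'|^2$ and $t_v/t$ are quadratic polynomials in $v$, with bounded coefficients and values in $[\frac14,\frac94]$. The properties of $m$ now bound all derivatives of $R_v$.
\end{proof}

\subsection{Whole-plane hulls}

\begin{proposition}\label{P:SLE-regular}
For every $\kappa>0$, the continuum $K=X+K_T$ is Schiffer regular.
\end{proposition}

\begin{proof}
Fix $|v|\le v_0$ and $z\notin H$. Let $\PP_z$ be the law of the whole-plane chain started from $z$, still denoted by $(K_t)$, and let $\tau$ be the first time that $K_t$ meets $H$. For $t<\tau$, let $\phi_t$, $a_t$, $\lambda_t$ be the objects of Lemma~\ref{L:variation} for $K_t$; the dependence of $\phi_t$ on $v$ is suppressed. Put $s(t)=\log\capa\Phi_vK_t$.

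\boldparagraph{The restriction martingale.}
Before $\tau$, the map $\Phi_v$ is conformal near $K_t$. By the transformation rule for Loewner chains \cite[Section~4.6]{Lawler05}, the sets $\Phi_vK_t$ form a chain with driving function $\widetilde U_t=\phi_t(U_t)$ and speed $s'(t)=\phi_t'(U_t)^2$. Comparing the two boundary flows gives
\[
\partial_t\phi_t(x)
=\phi_t'(U_t)^2\cot\frac{\phi_t(x)-\phi_t(U_t)}2-\phi_t'(x)\cot\frac{x-U_t}2 .
\]
Since $\cot(y/2)=2/y-y/6+O(y^3)$, at $x=U_t$ we obtain
\[
\partial_t\phi=-3\phi'',
\qquad
\partial_t\phi'=\frac{(\phi'')^2}{2\phi'}-\frac43\phi'''+\frac{\phi'-(\phi')^3}6 .
\]
Let $\mathsf h=(6-\kappa)/(2\kappa)$ and $S\phi=\phi'''/\phi'-\frac32(\phi''/\phi')^2$. Define
\[
M_t=\phi_t'(U_t)^{\mathsf h}\exp\int_{-\infty}^tI_u\,du,
\qquad
I_u=\frac{\mathsf h}6\Bigl(\phi_u'(U_u)^2-1-(3\kappa-8)S\phi_u(U_u)\Bigr).
\]
The integral converges by the next step. It\^o's formula gives, with all derivatives evaluated at $U_t$,
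\begin{equation}\label{E:Ito}
\frac{dM_t}{M_t}=\mathsf h\,\frac{\phi_t''}{\phi_t'}\,dU_t,
\qquad
d\widetilde U_t=\phi_t'\,dU_t+\Bigl(\frac\kappa2-3\Bigr)\phi_t''\,dt .
\end{equation}

\boldparagraph{Uniform bounds.}
Put $a=a_te^{-iU_t}$. Differentiating \eqref{E:Loewner} gives
\[
\partial_t\log\lambda_t
=\frac{1+|a|^2}{|1-a|^2}+\operatorname{Re}\frac{2a}{(1-a)^2}
=\frac{(1-|a|^2)^2}{|1-a|^4}.
\]
Since $1-|a|\le|1-a|\le2$ and $\frac12\le\phi_t'\le2$, Lemma~\ref{L:variation} yields
\[
|\partial_v^kI_t|\le C_k\lambda_t\frac{(1-|a|^2)^2}{|1-a|^4}=C_k\,\partial_t\lambda_t .
\]
We have $\lambda_t\le1$ for $t<\tau$, and $\lambda_t\to0$ as $t\to-\infty$. Consequently,
\begin{equation}\label{E:M}
|\partial_v^kM_t|\le C_k\quad(t<\tau),
\qquad
\lim_{t\to-\infty}M_t=1 .
\end{equation}
In particular, $M$ stopped at $\tau$ is a bounded martingale of mean one, where $M_\tau$ is defined as a limit.

\boldparagraph{The tilted law.}
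Under $M_\tau\PP_z$, Girsanov's theorem gives $U$ the drift $(3-\kappa/2)\phi_t''/\phi_t'$ before $\tau$. This cancels the drift of $\widetilde U$ in \eqref{E:Ito}. In the time $s$, the process $\widetilde U$ therefore has Brownian increments of variance $\kappa$, independent of the past. Continue it after $s(\tau)$ by independent Brownian increments. Because time extends to $-\infty$, its value modulo $2\pi$ at any time is uniform. The resulting chain thus has law $\PP_{\Phi_v(z)}$.

This chain equals $\Phi_vK_t$ at time $s(t)$ for $t<\tau$. If $\tau<\infty$, the same is true at $t=\tau$, because the complement of a hull is the Carath\'eodory kernel of the earlier complements and $\Phi_v$ preserves such kernels. Hence the chain first meets $\Phi_v(H)$ at time $s(\tau)$.

Now integrate over the starting point and the terminal time, with the substitutions $z\mapsto\Phi_v(z)$ and $t\mapsto s(t)$. On $\{t<\tau\}$, optional stopping replaces $M_\tau$ by $M_t$. This proves \eqref{E:regular} with
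\[
R_v=\frac{m(\Phi_v(X))}{m(X)}\,|\Phi_v'(X)|^2\,
\frac{m(s(T))}{m(T)}\,\phi_T'(U_T)^2\,M_T .
\]
By \eqref{E:variation}, $s(T)-T$ and all its $v$-derivatives are bounded. The required bounds on $R_v$ follow from this, Lemma~\ref{L:variation} and \eqref{E:M}.
\end{proof}

\section{Correlation dimensions and Fourier consequences}\label{S:dimension}

Put $u=2D_\kappa-1\in(0,1)$. By \eqref{E:D}, $u^2=2b(1-u)$, and hence $1+D_\kappa/b=u^{-2}$. Throughout this section let $s=u-1\in(-1,0)$. Direct substitution gives
\begin{equation}\label{E:algebra}
2D_\kappa+2b\bigl(1-\sqrt{1+D_\kappa/b}\bigr)=1,
\qquad
\gamma(s)=1-\frac{u(1-u)}2>0,
\qquad
\frac{2-\gamma(s)}{1-s}=D_\kappa .
\end{equation}

\subsection{From derivatives to energy}

\begin{lemma}\label{L:energy-upper}
Let $K$ be a continuum, $f=g_K^{-1}$ and $\alpha>0$. If
\[
\int_{1/2<|\zeta|<1}\bigl((1-|\zeta|)|f'(\zeta)|\bigr)^{-\alpha}\,d\zeta<\infty,
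\]
where $d\zeta$ is area, then $\dim_2\omega_K\ge\alpha$.
\end{lemma}

\begin{proof}
Extend $G$ by zero. It is the limit of $(G-t)^+$ as $t\downarrow0$, so it belongs to $W^{1,2}_{\mathrm{loc}}(\CC)$ and its gradient vanishes off $\Omega_K$. Moreover, $\Delta G=2\pi\omega_K$. For a square $Q$ of side $\rho$, testing against a cutoff function gives $\omega_K(3Q)^2\le C\int_{5Q}|\nabla G|^2$. Sum over the squares of a grid that meet $\partial\Omega_K$. By conformal invariance,
\[
\En_\rho(\omega_K)\le C\int_{\{d_K<5\rho\}}|\nabla G|^2
=C\int_{\{d_K(f(\zeta))<5\rho\}}\frac{d\zeta}{|\zeta|^2}.
\]
For small $\rho$, the last region lies in $\{|\zeta|>1/2\}$. There, Koebe's theorem gives $(1-|\zeta|)|f'(\zeta)|\le4d_K(f(\zeta))$. Markov's inequality now yields $\En_\rho(\omega_K)=O(\rho^\alpha)$.
\end{proof}

\begin{lemma}\label{L:energy-lower}
Let $f$ map $\DD$ conformally onto a domain in the sphere. Let $I\subset\partial\DD$ be open, and let $\nu_I$ be the image of length on $I$ under $f$. If $\dimH(\Theta_s(f)\cap I)\ge\gamma(s)$, then $\dim_2\nu_I\le D_\kappa$.
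\end{lemma}

\begin{proof}
Fix a small $\eps>0$. By countable stability, there is a set $E$ with closure in $I$ and $\dimH E>\gamma(s)-\eps$ on which $|f'((1-t)\zeta)|\le t^{-s-\eps}$, uniformly for all small $t$. For small $t$, the set $E$ contains at least $t^{-\gamma(s)+\eps}$ points that are $2t$-separated.

Let $\zeta$ be one of them, and let $J\subset I$ be the arc of length $t$ centered there. Seen from $(1-t)\zeta$, this arc has harmonic measure at least an absolute constant $c$. By the Schwarz lemma, $f((1-t)\zeta)$ is within $2t^{1-s-\eps}$ of $\partial f(\DD)$. Put $\rho=Ct^{1-s-\eps}$ with $C$ large. By the Beurling estimate, Brownian motion from that point exits $f(\DD)$ within distance $\rho/2$ with probability at least $1-c/2$.

The Poisson kernel at $(1-t)\zeta$ is $O(1/t)$. Hence a subset of $J$ of length at least $c't$ is mapped into a disc of diameter $\rho$. The arcs $J$ are disjoint, so
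\[
\En_\rho(\nu_I)\ge c''t^{2-\gamma(s)+\eps}.
\]
Let $t\downarrow0$ and then $\eps\downarrow0$, and use \eqref{E:algebra}.
\end{proof}

\subsection{The SLE exponent}

\begin{proposition}\label{P:SLE-dim}
Almost surely, $\dim_2\omega_{K_0}=D_\kappa$.
\end{proposition}

\begin{proof}
The function $\alpha\mapsto2\alpha+2b(1-\sqrt{1+\alpha/b})$ is strictly increasing and equals $1$ at $D_\kappa$. By Fact~\ref{F:BS}, the integral in Lemma~\ref{L:energy-upper} has finite expectation for every $0<\alpha<D_\kappa$. This proves the lower bound.

For the upper bound, fix $\eps>0$ and condition on the chain up to time $-\eps$. Let $\eta$ be the radial $\SLE_\kappa$ curve obtained by applying $g_{-\eps}$ to the future. Let $\sigma$ be the first time it is at distance $1/2$ from its starting point. Up to time change, the law of $\eta$ stopped at $\sigma$ is absolutely continuous with respect to that of similarly stopped chordal $\SLE_\kappa$ aimed at the antipodal point \cite{SW}. The map $\varphi=g_{-\eps}\circ f_0$ fixes $0$ and sends $\DD$ onto a component of $\DD\setminus\eta[0,\eps]$. By Fact~\ref{F:GMS}, $\dimH\Theta_s(\varphi)=\gamma(s)$ almost surely on $\{\sigma>\eps\}$.

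Let $\zeta\in\Theta_s(\varphi)$. Since $s<0$, the radial limit $\varphi(\zeta)$ exists and differs from $\varphi((1-t)\zeta)$ by $o(t)$. The Schwarz lemma gives $|\varphi((1-t)\zeta)|\le1-t$, so $|\varphi(\zeta)|<1$. Also $\varphi(\zeta)\ne0$, because it lies on $\partial\varphi(\DD)$. Thus $g_{-\eps}^{-1}$ has a finite nonzero derivative at $\varphi(\zeta)$, and $\zeta\in\Theta_s(f_0)$.

Lemma~\ref{L:energy-lower} now gives $\dim_2\omega_{K_0}\le D_\kappa$ on $\{\sigma>\eps\}$. The probability of this event tends to one as $\eps\downarrow0$.
\end{proof}

\subsection{The Brownian exponent}

\begin{proposition}\label{P:BM-dim}
Almost surely, $\dim_2\omega_{W[0,1]}=11/12$.
\end{proposition}

\begin{proof}
Write $K=W[0,1]$ and $\omega=\omega_K$, and fix a small $\eps>0$.

\boldparagraph{Annular crossings.}
Start Brownian motion uniformly on one boundary circle of an annulus, and stop it on the other. A \emph{crossing} is the trace after its last visit to the initial circle. By time reversal, its law is the same in both directions; see \cite{LSWsharp}.

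Let the ratio of the radii be $L\ge4$. After reaching twice the inner radius, an outward crossing is a uniformly started Brownian motion conditioned on an event of probability $\log2/\log L$. By Fact~\ref{F:xi}, four independent crossings therefore satisfy
\begin{equation}\label{E:crossings}
\PP\bigl((Y^1\cup Y^2)\cap(Y^3\cup Y^4)=\emptyset\bigr)\le C_\eps L^{-35/12+\eps}.
\end{equation}

\boldparagraph{The lower bound.}
Fix $R>1$, and work on $E_R=\{1/R\le\diam K\le R\}$; constants may depend on $R$ and $\eps$. We have
\[
\En_\rho(\omega)\le C\rho^{-2}\int\omega(\overline B(z,\rho))^2\,dz .
\]
A contributing disc meets $W[0,\frac12]$ or $W[\frac12,1]$. By time reversal and translation, it suffices to treat the first case, in which $|z|\le R+1$. By the Beurling estimate, the points $|z|\le16\rho$ contribute $O(\rho)$ to the right-hand side.

For the other points, put $l=\min\{|z|/2,\rho^\eps\}$ and consider the annulus $2\rho<|x-z|<l$. Before hitting $\overline B(z,\rho)$, the path $W$ makes a first inward crossing $Y^1$. Afterwards it makes a first outward crossing $Y^2$. The probability that the disc is hit by time $\frac12$ and $Y^2$ is unfinished at time $1$ is $O(\exp(-c\rho^{-2\eps}))$.

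The hitting distribution on a circle has density at most $3$ when the starting radius is at least twice, or at most half, that of the circle. By the strong Markov property, the law of $(Y^1,Y^2)$ has density at most $9$ with respect to two independent crossings.

A Brownian motion from infinity that contributes to $\omega(\overline B(z,\rho))$ must first reach radius $2l$ about $z$ without hitting $K$. It must then cross the annulus without hitting $K$. When $Y^1\cup Y^2\subset K$, the Beurling estimate and the same density bound give
\[
\omega(\overline B(z,\rho))
\le Cl^{1/2}\,\PP\bigl(Y^3\cap(Y^1\cup Y^2)=\emptyset\bigm|Y^1,Y^2\bigr),
\]
with $Y^3$ an independent crossing. By \eqref{E:crossings} and $l\ge c\rho^\eps|z|$, the square of the right-hand side has expectation at most
\[
Cl(\rho/l)^{35/12-\eps}\le C\rho^{35/12-3\eps}|z|^{-23/12}.
\]
This is integrable over $|z|\le R+1$. Hence $\E[\En_\rho(\omega);E_R]\le C\rho^{11/12-3\eps}$. Apply Markov's inequality and Borel--Cantelli along dyadic $\rho$, and then let $\eps\downarrow0$ and $R\uparrow\infty$. We obtain $\dim_2\omega\ge11/12$.

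\boldparagraph{The upper bound.}
By Fact~\ref{F:exc}(2), we may replace $K$ by $K'=e^1[0,t_1]\cup e^2[0,t_2]$, where $e^1,e^2$ are independent half-plane excursions and $t_1,t_2>0$. Let $\eta$ be the right boundary of the two complete excursions. Let $f$ map $\DD$ conformally onto the domain $O$ between $\eta$ and $[0,\infty)$. For $R>0$, let $I_R$ be the open arc corresponding to $\eta$ before its first exit from $B(0,R)$.

Take $\kappa=8/3$. By Facts~\ref{F:exc}(1) and~\ref{F:GMS}, $\dimH\Theta_s(f)=\gamma(s)$. The map $f$ extends conformally across the arc corresponding to $(0,\infty)$. So, apart from at most two points, $\Theta_s(f)\subset\bigcup_RI_R$. Thus $\dimH(\Theta_s(f)\cap I_R)$ increases to $\gamma(s)$ as $R\to\infty$. Its law is independent of $R$ by scaling, so almost surely it equals $\gamma(s)$ for every $R$. Lemma~\ref{L:energy-lower} gives $\dim_2\nu_{I_R}\le11/12$ for every $R$.

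The sets $e^j[t_j,\infty)$ are closed and omit $0$. Hence $f(I_R)\subset K'$ for small $R$. Since $O\subset\Omega_{K'}$, a Brownian motion leaving $O$ through $f(I_R)$ leaves $\Omega_{K'}$ at the same point. Harnack's inequality gives $\omega_{K'}\ge c\,\nu_{I_R}$ for some random $c>0$. Therefore $\dim_2\omega_{K'}\le11/12$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{T:BM} and~\ref{T:SLE}]
The continua of Section~\ref{S:models} have the laws of $X+e^{T/2}W[0,1]$ and $X+e^TK_0$. By Propositions~\ref{P:BM-regular} and~\ref{P:SLE-regular} and Theorem~\ref{T:main}, their harmonic measures satisfy $\dimF=\dim_2$ almost surely. Harmonic measure commutes with similarities, and similarities preserve both dimensions. The same equality therefore holds for $W[0,1]$ and $K_0$. Propositions~\ref{P:BM-dim} and~\ref{P:SLE-dim} give the values.
\end{proof}

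\begin{proof}[Proof of Corollary~\ref{C:main}]
Since $D>0$, the measure $\omega$ is Rajchman. Makarov's theorem \cite{Makarov} gives $\dimH\omega=1>D$, so it is not Salem. Let $\pi$ be any orthogonal projection to a line. The transform of $\pi_\#\omega$ is a restriction of $\widehat\omega$, and $\En_\rho(\pi_\#\omega)\ge\En_\rho(\omega)$. Together with \eqref{E:trivial}, this gives
\[
D\le\dimF\pi_\#\omega\le\dim_2\pi_\#\omega\le\dim_2\omega=D
\]
on a single event of probability one.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BJ} Baverez, G., Jego, A.: Conformal welding and the matter--Liouville--ghost factorisation. Preprint, arXiv:2502.17076 (2025).

\bibitem{BDZ} Beliaev, D., Duplantier, B., Zinsmeister, M.: Integral means spectrum of whole-plane SLE. Commun. Math. Phys. 353, 119--133 (2017).

\bibitem{BS} Beliaev, D., Smirnov, S.: Harmonic measure and SLE. Commun. Math. Phys. 290, 577--595 (2009).

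\bibitem{CCFG1} Cai, Y., Chen, B., Fang, X., Guo, F.: Critical Gaussian multiplicative chaos on the circle is Rajchman. Preprint, arXiv:2608.28328 (2026).

\bibitem{CCFG2} Cai, Y., Chen, B., Fang, X., Guo, F.: Fourier asymptotics of critical Gaussian multiplicative chaos on the circle. Preprint, arXiv:2610.05985 (2026).

\bibitem{Source} Cai, Y., Cheng, G., Fang, X., Li, M., Qu, H., Xiao, C.: Canonical Mandelbrot cascades on curves are Rajchman. Preprint, arXiv:2607.15966 (2026).

\bibitem{CLS} Chen, C., Li, B., Suomala, V.: Fourier dimension of Mandelbrot multiplicative cascades. Commun. Math. Phys. 406, 182 (2025).

\bibitem{CHQW} Chen, X., Han, Y., Qiu, Y., Wang, Z.: Harmonic analysis of Mandelbrot cascades---in the context of vector-valued martingales. Preprint, arXiv:2409.13164 (2024).

\bibitem{Denisov} Denisov, I.V.: A random walk and a Wiener process near a maximum. Theory Probab. Appl. 28, 821--824 (1984).

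\bibitem{Duplantier} Duplantier, B.: Conformally invariant fractals and potential theory. Phys. Rev. Lett. 84, 1363--1367 (2000).

\bibitem{GV} Garban, C., Vargas, V.: Harmonic analysis of Gaussian multiplicative chaos on the circle. Probab. Theory Relat. Fields (2026); arXiv:2311.04027.

\bibitem{GQW} Gordina, M., Qian, W., Wang, Y.: Infinitesimal conformal restriction and unitarizing measures for Virasoro algebra. arXiv:2407.09426 (2024).

\bibitem{GMS} Gwynne, E., Miller, J., Sun, X.: Almost sure multifractal spectrum of Schramm--Loewner evolution. Duke Math. J. 167, 1099--1237 (2018).

\bibitem{Imhof} Imhof, J.-P.: Density factorizations for Brownian motion, meander and the three-dimensional Bessel process, and applications. J. Appl. Probab. 21, 500--510 (1984).

\bibitem{Kahane85} Kahane, J.-P.: Some Random Series of Functions, 2nd edn. Cambridge University Press, Cambridge (1985).

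\bibitem{Kahane93} Kahane, J.-P.: Fractals and random measures. Bull. Sci. Math. 117, 153--159 (1993).

\bibitem{Lawler99} Lawler, G.F.: Geometric and fractal properties of Brownian motion and random walk paths in two and three dimensions. In: Random Walks, Bolyai Soc. Math. Stud. 9, 219--258 (1999).

\bibitem{Lawler05} Lawler, G.F.: Conformally Invariant Processes in the Plane. American Mathematical Society, Providence (2005).

\bibitem{LSW2} Lawler, G.F., Schramm, O., Werner, W.: Values of Brownian intersection exponents, II: plane exponents. Acta Math. 187, 275--308 (2001).

\bibitem{LSWsharp} Lawler, G.F., Schramm, O., Werner, W.: Sharp estimates for Brownian non-intersection probabilities. In: In and Out of Equilibrium, Progr. Probab. 51, 113--131 (2002).

\bibitem{LSW03} Lawler, G.F., Schramm, O., Werner, W.: Conformal restriction: the chordal case. J. Am. Math. Soc. 16, 917--955 (2003).

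\bibitem{Leclerc} Leclerc, G.: Julia sets of hyperbolic rational maps have positive Fourier dimension. Commun. Math. Phys. 397, 503--546 (2023).

\bibitem{LQT} Lin, Z., Qiu, Y., Tan, M.: Harmonic analysis of multiplicative chaos, Part I: the proof of Garban--Vargas conjecture for 1D GMC. Preprint, arXiv:2411.13923 (2024).

\bibitem{Makarov} Makarov, N.G.: On the distortion of boundary sets under conformal mappings. Proc. London Math. Soc. 51, 369--384 (1985).

\bibitem{Mandelbrot} Mandelbrot, B.B.: Intermittent turbulence and fractal dimension: kurtosis and the spectral exponent $5/3+B$. In: Turbulence and Navier--Stokes Equations, Lecture Notes in Math. 565, 121--145 (1976).

\bibitem{Mattila} Mattila, P.: Fourier Analysis and Hausdorff Dimension. Cambridge University Press, Cambridge (2015).

\bibitem{OV} Orsoni, M.-A., Verreault, W.: Fourier decay of Gaussian multiplicative chaos and boundary geometry. Preprint, arXiv:2609.11761 (2026).

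\bibitem{Schiffer} Schiffer, M.: Variation of the Green function and theory of the $p$-valued functions. Am. J. Math. 65, 341--360 (1943).

\bibitem{SW} Schramm, O., Wilson, D.B.: SLE coordinate changes. New York J. Math. 11, 659--669 (2005).

\end{thebibliography}
\end{document}
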